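\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hm}{\mathcal{H}^1}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\hull}[1]{\widehat{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title{Packing measure of transcendental Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Julia set of a transcendental entire function always contains a continuum, but Bishop showed that it can have locally finite length and packing dimension 1. We prove that it never lies on a rectifiable curve. In fact, its one-dimensional packing measure fails to be $\sigma$-finite in every open set which it meets. Nothing is assumed about the growth, the singular values or the Fatou components of the function. An explicit infinite product shows that the result is sharp: for every gauge function which is $o(t)$, some transcendental Julia set has packing measure zero.
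\\ \\
\emph{Mathematics Subject Classification} 2020: primary: 37F10, 28A78; secondary: 30D05, 37F35, 30C85.
\\
\emph{Key words and phrases}: Julia set, entire function, packing measure, rectifiable curve, wandering domain, orbital set.
\end{abstract}

\section{Transcendental Julia sets}

\subsection{Entire functions, Julia sets, and wandering domains} \label{dyn}

Let $f$ be a transcendental entire function. The \emph{Fatou set} is the largest open set on which the iterates $f^n$ form a normal family, and the \emph{Julia set} $J=J(f)$ is its complement in $\C$. Both sets are completely invariant, and $J$ is perfect and unbounded. At most one point of $\C$ has a finite backward orbit, and such a point is called \emph{exceptional}. The \emph{blow-up property} says that if an open set $V$ meets $J$ and a compact set $X$ contains no exceptional point, then $X\subseteq f^n(V)$ for all large $n$. See \cite{bergweiler, bergrempe} for background.

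Multiply connected Fatou components will be central. Let $U$ be one, and let $U_n$ be the Fatou component containing $f^n(U)$. Baker \cite{baker84} proved that the $U_n$ are bounded and tend to infinity, and that $U_{n+1}$ surrounds $U_n$ for large $n$. Extending work of Zheng \cite{zheng}, Bergweiler, Rippon and Stallard \cite[Theorem 1.2]{brs} proved that for each $z_0\in U$ there is $\alpha>0$ such that
\begin{equation}\label{brs}
f^n(U)\supseteq\{z: |f^n(z_0)|^{1-\alpha}<|z|<|f^n(z_0)|^{1+\alpha}\}
\end{equation}
for all large $n$.

\subsection{Length and dimension}

We write $\Hm$ for one-dimensional Hausdorff measure, or \emph{length}. A \emph{gauge} is an increasing function $\varphi:(0,\infty)\to(0,\infty)$ with $\varphi(t)\to0$ as $t\to0$. A \emph{packing} of $X\subseteq\C$ is a finite family of disjoint open discs with centres in $X$. Set
\[
\Pm_0^\varphi(X)=\lim_{\delta\to0}\ \sup\sum_i\varphi(s_i),
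\]
where the supremum is over packings of $X$ with radii $s_i\leq\delta$. The associated \emph{packing measure} is
\[
\Pm^\varphi(X)=\inf\Big\{\sum_j\Pm_0^\varphi(X_j): X\subseteq\bigcup_jX_j\Big\},
\]
and we write $\Pm^1$ when $\varphi(t)=t$. Rectifiable curves have finite $\Pm^1$ measure, and sets of finite $\Pm^1$ measure have finite length. See \cite{mattila} for details.

How small can a transcendental Julia set be? Baker \cite{baker75} showed that it contains a non-degenerate continuum, and so has positive length. Larger lower bounds are known under extra assumptions. The Hausdorff dimension exceeds 1 when the singular values form a bounded set \cite{stallard}. The packing dimension is 2 when there are no multiply connected Fatou components and $f$ does not grow too slowly \cite{bergpack}. In the other direction, Bishop \cite{bishop} constructed a Julia set of finite spherical length and packing dimension 1. Further examples of dimension 1 appear in \cite{burlaz, zhang}, and Burkart \cite{burkart} obtained a dense set of packing dimensions in $(1,2)$.

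Bishop's example leaves open whether a transcendental Julia set can be smaller still, by lying on a rectifiable curve or by having locally finite $\Pm^1$ measure. As far as we know, this question originates with him. It cannot be decided by estimating dimension or length.

\subsection{Orbital sets}

Our approach is suggested by the work of Bartlett and Fraser \cite{bf} on the orbit of a bounded set under a Kleinian group. To estimate its box dimension they cut the orbit at distance $\delta$ from the boundary of hyperbolic space. The far pieces are treated one at a time and summed using the Poincar\'e series. The near pieces are treated all together, by covering a neighbourhood of the limit set.

We apply this cut to the backward orbit of a point of $J$, with a component $K$ of $J$ in place of the limit set. The far points are controlled by a sum of Green's functions, which is the analogue of the Poincar\'e series at exponent 1. The near points are controlled by the harmonic measure of a single set of discs along $K$. If $\Pm^1(J)$ were $\sigma$-finite, the near points would be negligible, and this turns out to force $f$ to be a polynomial.

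\section{Main results}

Our main result answers the question above for every transcendental entire function.

\begin{thm}\label{main}
Let $f$ be a transcendental entire function and let $V\subseteq\C$ be an open set which meets $J(f)$. Then $J(f)\cap V$ does not have $\sigma$-finite $\Pm^1$ measure.
\end{thm}

The proof is given in Section \ref{proof1}. Three examples mark the limits of the statement.
\begin{enumerate}
\item The function must be transcendental, since the Julia set of $z^2$ is a circle.
\item The function must be entire, since the Julia set of $2\tan z$ in $\C$ is the real line.
\item Packing measure cannot be replaced by Hausdorff measure, by Bishop's example.
\end{enumerate}

One might still hope to replace the gauge $t$ by a slightly smaller one. This is impossible, however small the change.

\begin{thm}\label{example}
Let $\varphi$ be a gauge with $\varphi(t)/t\to0$ as $t\to0$. Then there is a transcendental entire function $f$ with $\Pm^\varphi(J(f))=0$.
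\end{thm}

This is proved in Section \ref{proof2}. Packing dimension 1, as obtained in \cite{bishop}, gives the same conclusion for the gauges $t^{s}$ with $s>1$. Since rectifiable curves have finite $\Pm^1$ measure, Theorem \ref{main} has the following consequence.

\begin{cor}
No non-empty relatively open subset of the Julia set of a transcendental entire function can be covered by countably many rectifiable curves.
\end{cor}

The closure of a non-exceptional backward orbit contains the Julia set, and so we also obtain a statement about countable sets.

\begin{cor}
Let $f$ be a transcendental entire function, let $w$ be a non-exceptional point, and let $V$ be an open set which meets $J(f)$. Then no rectifiable curve passes through every point of $V\cap\bigcup_nf^{-n}(w)$.
\end{cor}

\section{Proof of Theorem \ref{main}}\label{proof1}

The notation $A\lesssim B$ stands for $A\leq CB$ with a positive constant $C$. In this section $C$ may depend on $f$ and on the sets and points which have been fixed. It never depends on the iterate $n$, and it depends on the cutting scale $\delta$ only when we write $\lesssim_\delta$. Open discs are denoted by $B(x,s)$, and solutions of equations are counted with multiplicity. The \emph{hull} $\hull X$ of a bounded set $X$ is the complement of the unbounded component of $\C\setminus X$.

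\subsection{Preliminary estimates and results from potential theory}

For bounded $X$, let $\Pi(X)$ be the supremum of $\sum s_i$ over packings of $X$ with radii $s_i\leq1$. The following facts are immediate from the definition. If $\Pm_0^1(X)<\infty$ then $\Pi(X)<\infty$. We have $\Pi(\overline X)=\Pi(X)$ and $\Hm(X)\lesssim\Pi(X)$. Finiteness of $\Pi$ is preserved by Lipschitz maps.

For a non-degenerate continuum $X$, let $G_X$ be the Green's function of the complement of $\hull X$ with pole at infinity, extended by zero on $\hull X$. It is continuous and subharmonic on $\C$. Its Riesz measure $\omega_X=\Delta G_X/2\pi$ is harmonic measure at infinity. We write $g_D$ for the Green's function of a bounded simply connected domain $D$. We need three classical results.

\emph{The F. and M. Riesz theorem} \cite[Chapter 10]{pommerenke}. If $\partial\hull X$ has finite length, then $\omega_X$ and length on $\partial\hull X$ have the same null sets.

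\emph{Zoretti's theorem} \cite{whyburn}. A component $K$ of a compact set $X\subseteq\C$ is enclosed by Jordan curves which miss $X$ and whose interiors lie in arbitrarily small neighbourhoods of $\hull K$. Applied after an inversion, this shows that if $W$ is a bounded domain, then each compact subset of $\hull W$ is enclosed by a Jordan curve in $W$.

\emph{The Poisson--Jensen formula} \cite{ransford}. If $F$ is entire, $p\in D$ and $F(p)\neq0$, then
\begin{equation}\label{jensen}
\log|F(p)|+\sum_{a\in D,\,F(a)=0}g_D(a,p)
\end{equation}
is the average of $\log|F|$ over $\partial D$ with respect to harmonic measure at $p$.

The next two lemmas are standard, and we include their short proofs.

\begin{lma}\label{green}
If $X$ is a continuum, $x\in X$ and $0<s\leq\frac12\diam X$, then $G_X\lesssim\omega_X(B(x,4s))$ on $\overline{B(x,s)}$, with an absolute constant.
\end{lma}

\begin{proof}
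Let $B=B(x,4s)$ and let $P$ be the Poisson integral of $G_X$ over $\partial B$. Then $G_X=P-\int_Bg_B(\cdot,y)\,d\omega_X(y)$ in $B$, and $g_B(z,y)\leq\log(8s/|z-y|)$. For each $t\in[0,s]$ there is $x_t\in X$ with $|x_t-x|=t$. Since $G_X(x_t)=0$, Harnack's inequality gives
\[
P(x)\lesssim P(x_t)\leq\int_B\log\frac{8s}{\big|t-|y-x|\big|}\,d\omega_X(y).
\]
Averaging over $t$ yields $P(x)\lesssim\omega_X(B)$. Finally, $G_X\leq P\lesssim P(x)$ on $\overline{B(x,s)}$.
\end{proof}

\begin{lma}\label{flux}
Let $X$ be a non-degenerate continuum. Suppose $v_1\leq v_2$ are continuous and subharmonic near $\hull X$, and that both vanish on $\hull X$. Then $\Delta v_1(\hull X)\leq\Delta v_2(\hull X)$.
\end{lma}

\begin{proof}
Let $\Psi$ map $\{|\zeta|>1\}$ conformally onto $\C\setminus\hull X$, fixing infinity. For small $t>0$ let $m_i(t)$ be the mean of $v_i\circ\Psi$ over $|\zeta|=e^t$. This is a convex function which tends to 0 as $t\to0$, and its right derivative is $\Delta v_i(\{G_X\leq t\})/2\pi$. Hence $\Delta v_i(\hull X)=2\pi\lim_{t\to0}m_i(t)/t$, and $m_1\leq m_2$.
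\end{proof}

The last preliminary lemma is elementary and may well be known.

\begin{lma}\label{length}
If $\Hm(J\cap V)<\infty$ for some open set $V$ which meets $J$, then $f$ has a multiply connected Fatou component.
\end{lma}

\begin{proof}
Almost every small circle about a point of $J\cap V$ meets $J$ in a finite set, see \cite[Theorem 7.7]{mattila}. So there is a disc $B$ meeting $J$ such that $\partial B\cap J$ consists of $p<\infty$ points, none of which is a critical point of an iterate of $f$. Choose $p+1$ disjoint discs in $B$ which meet $J$. By the blow-up property, some $w_0\in J$ has a preimage under the same iterate $F=f^n$ in each of them.

For $y\in J$, let $\nu(y)$ and $m(y)$ be the numbers of solutions of $F=y$ in $\overline B$ and on $\partial B$, respectively. Then $\sum_{y\in J}m(y)=p$, and
\[
\nu(y)-m(y)\leq\nu(w)\leq\nu(y)
\]
for all $w\in J$ near $y$. Pick $k\in\{0,\dots,p\}$ which lies in none of the intervals $[\nu(y)-m(y),\nu(y))$. Then $\{w\in J:\nu(w)>k\}$ is open and closed in $J$, is bounded, and contains $w_0$. By Zoretti's theorem, a Jordan curve in the Fatou set encloses a point of $J$. The Fatou component containing this curve is multiply connected.
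\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{Reductions}

Suppose that $J\cap V$ has $\sigma$-finite $\Pm^1$ measure. Then it is covered by countably many compact sets on which $\Pi$ is finite. By Baire's theorem, $\Pi(J\cap B)<\infty$ for some disc $B$ which meets $J$. Lemma \ref{length} then provides a multiply connected Fatou component.

Conjugating by a translation, we may assume that $0\in J$. By the results quoted in Section \ref{dyn}, after discarding finitely many iterates we have distinct Fatou components $U_n\supseteq f^n(U_0)$ and a point $z_0\in U_0$ with the following properties. The numbers $r_n=|f^n(z_0)|\geq2$ increase to infinity, and
\[
A_n:=\{r_n/2\leq|z|\leq2r_n\}\subseteq f^n(U_0)\qquad(n\geq0).
\]
In particular, $U_n$ lies inside $A_{n+1}$ and outside $A_{n-1}$, and all components of the Fatou and Julia sets are bounded.

There is no exceptional point. Indeed, suppose $f=w+Pe^g$ with $P$ a polynomial. Since $|f|>2r_n$ on the circle $|z|=r_n$, we get $|e^{-g}|\leq|P|$ on these circles for large $n$. Then $g$ is constant, which is impossible. So every bounded part of $J$ lies in $f^N(J\cap B)$ for some $N$, and therefore
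\begin{equation}\label{finite}
\Pi(J\cap B(0,r))<\infty\quad\text{and}\quad\Hm(J\cap B(0,r))<\infty\qquad\text{for all }r>0.
\end{equation}

Call a component $K$ of $J$ \emph{essential} if $U_1\subseteq\hull K$, and put
\[
R_n=R_n(K)=\max_K|f^n|.
\]
We have $f^n(U_1)\supseteq A_{n+1}$, so $R_n\geq2r_{n+1}$ by the maximum principle. The connected set $f^n(K)$ misses $A_{n+1}$, and hence
\begin{equation}\label{outside}
|f^n|>2r_{n+1}\quad\text{on }K.
\end{equation}

\subsubsection{The oscillation on a Julia component}

\begin{lma}\label{osc}
For each essential $K$ there is $\tau\geq0$ such that $\log|f^n|\geq\log R_n-\tau$ on $K$ for all $n$.
\end{lma}

\begin{proof}
Write $F=f^n$. Choose $m$ with $K\subseteq B(0,r_m)$, and let $D=B(0,r_{m+2})$. We have $|F|\leq r_{m+n+1}/2$ on $K$ by the maximum principle, and $|F|\geq2r_{m+n+1}$ on $\partial D$. Together with \eqref{outside}, this gives
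\[
2|F(z_0)|\leq|w|\leq\tfrac14\min_{\partial D}|F|\qquad(w\in F(K)).
\]
Let $g=g_D(\cdot,z_0)$ and $N(w)=\sum_{z\in D,\,F(z)=w}g(z)$. Applying \eqref{jensen} to $F-w$ shows that $N$ is smooth near $F(K)$ and that, on $F(K)$,
\[
N(w)=c_n-\log|w|+O(1).
\]
Here $c_n$ does not depend on $w$ and the error is bounded by an absolute constant. The set $N(F(K))$ is an interval. By the chain rule and a change of variables, its length is at most
\[
\int_{F(K)}|\nabla N|\,d\Hm\leq\int_{F(K)}\sum_{z\in D,\,F(z)=w}\frac{|\nabla g(z)|}{|F'(z)|}\,d\Hm(w)\leq\int_{J\cap D}|\nabla g|\,d\Hm,
\]
where we ignore the finitely many critical values of $F|_D$. The last integral does not depend on $n$. It is finite by \eqref{finite}, since $J\cap D$ is a compact subset of $D\setminus\{z_0\}$.
\end{proof}

\subsubsection{Counting the backward orbit}

The following lemma is the heart of the proof. It carries a bound for $\log|f^n|$ from a Julia component to the Fatou set outside it.

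\begin{lma}\label{key}
Let $K$ be essential, and let $Z_n$ be the number of zeros of $f^n$ in $\hull K$. There is a Jordan curve $\sigma$ in the Fatou set, enclosing $K$, such that for all large $n$
\[
\max_\sigma\log|f^n|\lesssim\log R_n\qquad\text{and}\qquad Z_n\lesssim\log R_n.
\]
\end{lma}

\begin{proof}
Let $\rho(z)=\dist(z,K)$. Take a maximal disjoint family of discs $B(a_i,\rho_i/2)$ with $a_i\in J$ and $\rho_i=\rho(a_i)\in(0,1)$. By \eqref{finite},
\begin{equation}\label{sum}
\sum_i\rho_i<\infty.
\end{equation}
By maximality, and since $\rho$ is 1-Lipschitz, each $a\in J$ with $0<\rho(a)<1$ satisfies
\begin{equation}\label{near}
\rho_i/3<\rho(a)<3\rho_i\quad\text{and}\quad|a-a_i|<2\rho_i\qquad\text{for some }i.
\end{equation}
Fix $\delta_0\in(0,1)$ so small that $6\sum_{\rho_i\leq3\delta_0}\rho_i$ is less than the length of the projection of $K$ to the real axis. Fix a Jordan curve $\sigma$ in the Fatou set which encloses $K$ and whose interior $D$ lies in the $\delta_0$-neighbourhood of $\hull K$.

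Write $F=f^n$ and $K_n=F(K)$, and put
\[
v=G_{K_n}\circ F,\qquad M_n=\max_\sigma v.
\]
The function $v$ is non-negative, continuous and subharmonic. It is harmonic on the Fatou set because $K_n\subseteq J$. It vanishes on $\hull K$ because $F(\hull K)\subseteq\hull{K_n}$. Since $K_n\subseteq\overline{B(0,R_n)}$, we also have
\begin{equation}\label{logF}
\log|F|\leq v+\log R_n.
\end{equation}
We first bound $Z_n$ from below in terms of $M_n$. We then bound it from above by cutting at distance $\delta$ from $K$.

\medskip\noindent\emph{The lower bound.} Let
\[
X=\hull K\cup\bigcup_{\rho_i\leq3\delta_0}\overline{B(a_i,3\rho_i)}.
\]
Each of these discs meets $K$, so $X$ is a continuum by \eqref{sum}. The boundary of $\hull X$ has finite length by \eqref{finite} and \eqref{sum}. By the choice of $\delta_0$, a set of vertical lines of positive measure meet $K$ but miss all the discs. The highest point of $K$ on such a line lies in $\partial\hull X$. Thus $\Hm(K\cap\partial\hull X)>0$, and $\omega_X(K)>0$ by the Riesz theorem.

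By \eqref{near}, the open set $D\setminus\hull X$ lies in the Fatou set, so $v$ is harmonic there. Harnack's inequality in the Fatou component containing $\sigma$ gives $M_n\lesssim\min_\sigma v$. The maximum principle in $D\setminus\hull X$ now gives $M_nG_X\lesssim v$ on $D$. By Lemma \ref{flux},
\[
M_n\,\omega_X(K)\lesssim\Delta v(\hull K).
\]

To estimate the right-hand side, take a Jordan curve $\sigma'$ in the Fatou set which encloses $K$ but no zeros of $F$ other than those in $\hull K$. This curve may depend on $n$. The connected set $F(\sigma')$ misses $K_n$. It cannot lie in a bounded component of $\C\setminus K_n$, since then $|F|<R_n$ on $\sigma'$, contrary to the maximum principle. So it misses the connected set $\hull{K_n}$, which contains $A_{n+1}$ and hence 0. By the argument principle, every point of $\hull{K_n}$ has exactly $Z_n$ preimages inside $\sigma'$. Now $v=\int\log|F-w|\,d\omega_{K_n}(w)+\text{const}$, so $\Delta v$ has mass $2\pi Z_n$ inside $\sigma'$. We conclude that
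\begin{equation}\label{lower}
M_n\lesssim Z_n.
\end{equation}

\medskip\noindent\emph{Zeros near $K$.} Let $\tau$ be as in Lemma \ref{osc}, and put $\Lambda=e^{\tau+1}$ and $\lambda=34\Lambda$. For $\delta\in(0,1)$ let
\[
O_\delta=\bigcup_{a\in J,\ 0<\rho(a)<\delta}B(a,\lambda\rho(a))\ \subseteq\bigcup_{\rho_i\leq3\delta}B(a_i,(3\lambda+2)\rho_i),
\]
where the inclusion comes from \eqref{near}. By \eqref{sum}, the sum of the radii on the right tends to 0 with $\delta$. Hence $\bigcap_\delta O_\delta$ has length zero, and the Riesz theorem gives
\begin{equation}\label{small}
\omega_K(O_\delta)\to0\qquad\text{as }\delta\to0.
\end{equation}
From now on $\delta$ is so small that $O_\delta\subseteq D$ and every disc in $O_\delta$ has radius at most $\frac12\diam K$.

Suppose that $x\in K$ and $B(x,4\Lambda s)\subseteq O_\delta$, and let $k$ be the number of zeros of $F$ in $B(x,s)$. By \eqref{jensen}, \eqref{logF} and Lemma \ref{osc},
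\[
k(\tau+1)\leq\max_{\overline{B(x,\Lambda s)}}\log|F|-\log|F(x)|\leq\max_{\overline{B(x,\Lambda s)}}v+\tau.
\]
Whether or not $k=0$, it follows that $k$ is at most the maximum of $v$ on this disc. The maximum principle in $D\setminus\hull K$ gives $v\lesssim M_nG_K$ on $D$. So, by Lemma \ref{green},
\begin{equation}\label{local}
k\lesssim M_n\,\omega_K(B(x,4\Lambda s)).
\end{equation}

Consider the finitely many zeros $a$ of $F$ with $\rho(a)<\delta$. They lie in $J$, and none lies on $K$ by \eqref{outside}. Hence
\[
s(a):=\lambda^{-1}\dist(a,\C\setminus O_\delta)\geq\rho(a).
\]
From the discs $B(a,s(a))$ select disjoint ones $B(b_j,s_j)$ such that the discs $B(b_j,3s_j)$ cover all these zeros. Choose $x_j\in K$ with $|x_j-b_j|\leq s_j$. Then
\[
B(b_j,3s_j)\subseteq B(x_j,4s_j)\quad\text{and}\quad B(x_j,16\Lambda s_j)\subseteq B(b_j,\lambda s_j/2)\subseteq O_\delta.
\]
The discs $B(b_j,\lambda s_j/2)$ have overlap bounded in terms of $\lambda$. Indeed, if one of them contains $z$, then $\lambda s_j$ is within a factor 2 of $\dist(z,\C\setminus O_\delta)$, and the discs $B(b_j,s_j)$ are disjoint. Summing \eqref{local} over $j$ gives
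\begin{equation}\label{nearcount}
\#\{a:F(a)=0,\ \rho(a)<\delta\}\lesssim M_n\,\omega_K(O_\delta).
\end{equation}

\medskip\noindent\emph{Zeros far from $K$.} The compact set $Y=\{z\in\hull K:\rho(z)\geq\delta\}$ is covered by finitely many bounded components $\Omega$ of $\C\setminus K$. These are simply connected. If $\Omega$ misses $J$, it contains no zeros of $F$. Otherwise the blow-up property provides $p\in\Omega$ which is mapped to $z_0$ by some iterate, so that $|F(p)|\geq1$ for large $n$. Then \eqref{jensen} gives
\[
\sum_{a\in\Omega,\,F(a)=0}g_\Omega(a,p)\leq\log R_n.
\]
Since $g_\Omega(\cdot,p)$ has a positive lower bound on $Y\cap\Omega$, for large $n$ we get
\begin{equation}\label{farcount}
\#\{a\in Y:F(a)=0\}\lesssim_\delta\log R_n.
\end{equation}

\medskip
Combining \eqref{lower}, \eqref{nearcount} and \eqref{farcount}, we obtain
\[
Z_n\leq C\,\omega_K(O_\delta)\,Z_n+C_\delta\log R_n
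\]
for large $n$, with $C$ independent of $\delta$ and $n$. By \eqref{small} we can fix $\delta$ with $C\omega_K(O_\delta)\leq1/2$. This gives $Z_n\lesssim\log R_n$, and the other assertion follows from \eqref{lower} and \eqref{logF}.
\end{proof}

\subsubsection{Conclusion}

Next we carry a bound for $\log|f^n|$ from a Fatou component to its outer boundary. If $W$ is a Fatou component, then $\hull W$ is a simply connected domain whose boundary is a continuum in $J$.

\begin{lma}\label{inner}
Let $W$ be a Fatou component with $U_1\subseteq\hull W$, let $p\in W$, and let $K$ be the component of $J$ containing $\partial\hull W$. Then $K$ is essential and $\log R_n(K)\lesssim\log|f^n(p)|$ for all large $n$.
\end{lma}

\begin{proof}
We have $\hull W\subseteq\hull K$, so $K$ is essential. Write $F=f^n$. Since $\sup_W|F|\geq r_{n+1}$, the Fatou component containing $F(W)$ lies outside $A_n$. Thus $\log|F|$ is positive and harmonic on $W$, and $\log|F(p)|\to\infty$ as $n\to\infty$.

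By Lemma \ref{key} we can fix $\eta>0$ with $\eta Z_n\leq\frac12\log R_n$ for large $n$. Let $g=g_{\hull W}(\cdot,p)$ and $D=\{g>\eta\}$, so that $g_D(\cdot,p)=g-\eta$. Apply \eqref{jensen} in $\hull W$, using Lemma \ref{osc}, and then in $D$. This gives
\[
\log R_n-\tau\leq\log|F(p)|+\sum_{a\in\hull W,\,F(a)=0}g(a)\leq\eta Z_n+\max_{\overline D}\log|F|.
\]
Some Jordan curve in $W$ encloses $\overline D$. By the maximum principle and Harnack's inequality, $\max_{\overline D}\log|F|\lesssim\log|F(p)|$, and the lemma follows.
\end{proof}

We now alternate the last two lemmas. Start with $W_0=U_1$ and $p_0=f(z_0)$. Given $W_j$, let $K^j$ be the component of $J$ containing $\partial\hull{W_j}$, and let $\sigma_j$ be the curve which Lemma \ref{key} provides for $K^j$. Let $W_{j+1}$ be the Fatou component containing $\sigma_j$, and pick $p_{j+1}\in\sigma_j$. By induction, for each fixed $j$ and all large $n$,
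\begin{equation}\label{chain}
\log R_n(K^j)\lesssim_j\log|f^n(p_0)|=\log r_{n+1}.
\end{equation}

The curve $\sigma_j$ has $K^j$ inside it and $K^{j+1}$ outside it, so the continua $K^j$ are pairwise disjoint. Each has length at least $2r_1$, because its hull contains $A_1$. By \eqref{finite} they cannot all lie in $B(0,r_2)$. So some $K^j$ lies outside $A_2$, and then its hull contains $U_2$. Since $f^n(U_2)\supseteq f(A_{n+1})$, the estimate \eqref{chain} gives
\[
\max_{|z|=r_{n+1}}\log|f(z)|\leq\log R_n(K^j)\lesssim\log r_{n+1}
\]
for all large $n$. By Cauchy's estimates $f$ is a polynomial. This contradiction proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{example}}\label{proof2}

As in \cite{bishop}, the function is an infinite product which is close to a monomial away from its zeros, and the Julia set consists of curves and tiny `petals'. What is new is that we choose where the preimages of each zero fall. We then separate large and small petals, as in \cite{bf}.

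Choose an increasing concave function $h$ on $[0,\infty)$, continuous and zero at 0, with $\varphi(t)=o(th(t))$ as $t\to0$. Define $\Pi_h$ like $\Pi$, but with $\sum s_ih(s_i)$ in place of $\sum s_i$. It suffices to show that $\Pi_h$ is finite on bounded parts of $J(f)$. By concavity, a map with Lipschitz constant $C\geq1$ increases $\Pi_h$ by a factor of at most $C^2$.

Choose $y_k\in(0,1]$, for $k\geq1$, with $y_{k+1}\leq y_k/2$ and $\sum h(2y_k)<\infty$. Let $L$ be a large absolute constant, and put $x_k=L+y_k$ and $E=\{L,x_1,x_2,\dots\}$. Then
\begin{equation}\label{comb}
\Pi_h(E\times[0,2\pi])<\infty.
\end{equation}
Indeed, in any packing the discs of radius at most $2y_k$ centred on the segment over $x_k$ contribute $\lesssim h(2y_k)$. Every remaining disc contains a disc of half its radius centred on the segment over $L$, so these have bounded total radius.

\subsection{The function}

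Let $\Delta_n=L(3/2)^n$. Choose integers $0=m_0<m_1<\cdots$ with $2^{m_k}y_k/2\geq\Delta_{m_k}$ for $k\geq1$. Put $t_0=0$ and define
\[
\phi(t)=2L+1+t+\sum_{k\geq0}\max\{t-t_k,0\},\qquad t_k=\phi^{m_k}(x_k)\quad(k\geq1).
\]
This is a valid recursion: the $t_k$ increase, and only $t_0,\dots,t_{k-1}$ enter the computation of $t_k$. Our function is
\[
f(z)=e^{2L+1}z\prod_{k\geq0}(1+ze^{-t_k}).
\]

Let $I_n=[\phi^n(0),\phi^{n+1}(0)]$, so that $t_k\in I_{m_k}$. The slopes of $\phi$ on $I_n$ are integers between 2 and $n+2$, so those of $\phi^n$ on $I_0$ lie between $2^n$ and $(n+1)!$. Put
\[
T=\{t_k:k\geq0\},\qquad T^+=\bigcup_{j\geq0}\phi^j(T),\qquad Q_n=\phi^n(\{L\}\cup\{x_k:m_k>n\}),
\]
and $Q=\bigcup_nQ_n$. The point $x_k$ is at least $y_k/2$ from the rest of $E$, and $E$ is at least $L$ from the endpoints of $I_0$. Hence
\begin{equation}\label{sep}
\dist(Q_n,T^+)\geq\Delta_n\qquad\text{and}\qquad\dist(\phi(t_k),Q\cup T)\geq\Delta_{m_k},
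\end{equation}
and $t_k$ is at least $\Delta_{m_k}$ from the rest of $T$. Every point of $Q\cup T$ larger than $L+1$ lies in $\phi(Q)$, so
\begin{equation}\label{expand}
\dist(\phi(t),Q\cup T)\geq\min\{L,2\dist(t,Q)\}\qquad(t\geq0).
\end{equation}

For $w=t+iy$ with $t\geq0$, let $d(t)=1+\#\{k:t_k<t\}$ and $\Phi(w)=\phi(t)+id(t)y$. The map $\Phi$ is injective, and is a similarity on each strip between consecutive points of $T$. Taking logarithms of the factors of $f$ shows that, when $\dist(t,T)\geq3$,
\[
f(e^w)=\exp(\Phi(w)+\eta(w)),\qquad|\eta(w)|,\ |\eta'(w)|\leq5e^{-\dist(t,T)},
\]
with $\eta$ holomorphic and $2\pi i$-periodic. By \eqref{expand}, the open set where $|z|>1$ and $\dist(\log|z|,Q\cup T)>3$ is forward invariant. It therefore lies in the Fatou set. So each $z\in J$ either has $\dist(\log|z|,Q)\leq3$ or lies in one of the sets
\[
S_0=\{|z|\leq e^3\},\qquad S_k=\{|\log|z|-t_k|\leq3\}\quad(k\geq1).
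\]

\subsection{The Julia set}

Put
\[
R_k=\exp(\phi(t_k)-\Delta_{m_k}+3),\qquad Y_k=R_k^{-1}\big(J\cap\overline{B(0,R_k)}\big),\qquad\kappa_k=e^{-\Delta_{m_k}/2}.
\]
Near $S_k$, writing $\xi=ze^{-t_k}$, we have
\[
f(z)=e^{\phi(t_k)}\xi^{k+1}(1+\xi)e^{\eta_k(\xi)},\qquad|\eta_k|,\ |\eta_k'|\lesssim e^{-\Delta_{m_k}}.
\]
If $z\in J\cap S_k$, then $\log|f(z)|\leq\phi(t_k)+3k+8$. As $f(z)\in J$ and $k\leq m_k$, the second part of \eqref{sep} forces $|f(z)|\leq R_k$. It follows that $\xi$ is within $\kappa_k$ of $-1$ or, when $k=0$, of $-1$ or $0$. On each of these small discs the derivative of $\xi^{k+1}(1+\xi)e^{\eta_k}$ is within $1/2$ of $1$ or of $-1$. Inverting $f$, we see that the part of $e^{-t_k}J$ in each disc is a $\kappa_k$-Lipschitz image of a subset of $Y_k$.

To describe the rest of $J$ we straighten it. Let $\chi$ be a 1-Lipschitz function with values in $[0,1]$, equal to 1 within distance 4 of $Q$ and to 0 beyond distance 5. On the closed right half-plane define
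\[
\theta(w)=w+\chi(t)\eta(w)/d(t),\qquad F=\Phi\circ\theta,\qquad\theta_j=\Phi^{-j}\circ\theta\circ\Phi^j.
\]
Then $f(e^w)=e^{F(w)}$ wherever $\chi=1$. By \eqref{sep}, $\theta$ is the identity near the vertical lines over $T^+$, and over $I_n$ the supremum and Lipschitz constant of $\theta-\mathrm{id}$ are $\lesssim e^{-\Delta_n}$. Between consecutive lines over $\phi^{-j}(T^+)$ the map $\Phi^j$ is an expanding similarity. Hence the supremum and Lipschitz constant of $\theta_j-\mathrm{id}$ are $\lesssim e^{-\Delta_j}$ on the whole half-plane. For large $L$, the maps
\[
H_j=\theta_{j-1}\circ\cdots\circ\theta_0=\Phi^{-j}\circ F^j
\]
therefore converge to a 2-bi-Lipschitz homeomorphism $H$ of the half-plane with $|H-\mathrm{id}|\leq1$. It commutes with translation by $2\pi i$ and fixes the lines over $T$. Define the \emph{skeleton}
\[
\Sigma=\{0\}\cup\exp H^{-1}\{w:\re w\in Q\cup T\}.
\]

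Let $z=e^w\in J$, with $\re w$ within 3 of $Q_n$. Then $\re F^j(w)$ stays within 3 of $Q_{n+j}$ until the orbit of $z$ enters some $S_k$, which can only happen at time $j=m_k-n$. If it never happens, then $\re H_j(w)$ is within $3\cdot2^{-j}$ of $Q_n$ for all $j$, and so $z\in\Sigma$. If it does happen, then $w'=F^j(w)$ lies within $2\kappa_k$ of a point $t_k+(2l+1)\pi i$. By \eqref{expand}, the $\Phi$-orbit of $w'$ stays where $\chi=0$. Hence $H(w)=H_j(w)$, that is,
\[
z=\exp H^{-1}\Phi^{-j}(w').
\]
Here $\Phi^{-j}$ is a contracting similarity near the line over $t_k$, and it maps this line to the line over $\phi^n(x_k)\in Q_n$. For given $n<m_k$, the choices of $l$ give at most $(m_k+1)!$ different sets of points $z$.

We call these sets, and the one or two pieces of $J\cap S_k$, \emph{petals of type $k$}. There are at most $(m_k+2)!$ of them, and $J$ is covered by $\Sigma$ and the petals of all types. Let $\Sigma_i=R_i^{-1}(\Sigma\cap B(0,2R_i))$. The description above gives an absolute constant $C_0$ with the following property. If a petal of type $k$ meets $\overline{B(0,R_i)}$, then after scaling by $R_i^{-1}$ it is a $c_k$-Lipschitz image of a subset of $Y_k$ and lies within $c_k/2$ of $\Sigma_i$, where $c_k=C_0\kappa_k$.

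\subsection{The packing estimate}

Let $W_k=((m_k+2)!)^2$. We take $L$ so large that
\begin{equation}\label{poincare}
\sum_{k\geq0}(m_k+2)!\,c_kW_k\leq1/2.
\end{equation}
Apart from a point and a circle, $\Sigma_i$ is covered by uniformly Lipschitz images of subsets of $\phi^n(E)\times[0,2\pi]$ with $n\leq m_i+1$. So \eqref{comb} gives $\Pi_h(\Sigma_i)\leq C_1W_i$, with $C_1$ independent of $i$.

Let $\Pi_h^\delta$ be defined like $\Pi_h$, using only radii in $[\delta,1]$. The sets $Y_k$ lie in the closed unit disc, so
\[
\beta=\sup_k\Pi_h^\delta(Y_k)/W_k<\infty.
\]
Consider a packing of $Y_i$ with radii in $[\delta,1]$, and assign each disc not centred on $\Sigma_i$ to a scaled petal containing its centre. Suppose a disc is centred on $\Sigma_i$, or has radius greater than $c_k$ and is assigned to a petal of type $k$. Then it contains a disc of half its radius centred on $\Sigma_i$. All such discs together contribute at most $4C_1W_i$. The remaining discs assigned to a given petal of type $k$ pull back to a packing of $Y_k$, with radii multiplied by $1/c_k$. They contribute at most $c_k\Pi_h^\delta(Y_k)\leq c_kW_k\beta$. By \eqref{poincare},
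\[
\Pi_h^\delta(Y_i)\leq4C_1W_i+\beta/2.
\]
Thus $\beta\leq8C_1$, independently of $\delta$, and so $\Pi_h(Y_i)<\infty$ for every $i$. Since $R_i\to\infty$, it follows that $\Pm^\varphi(J(f))=0$. \qed

\begin{thebibliography}{99}

\bibitem{baker75} I. N. Baker, The domains of normality of an entire function, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} \textbf{1} (1975), 277--283.

\bibitem{baker84} I. N. Baker, Wandering domains in the iteration of entire functions, \emph{Proc. London Math. Soc.} \textbf{49} (1984), 563--576.

\bibitem{bf} T. Bartlett and J. M. Fraser, Dimensions of Kleinian orbital sets, arXiv preprint (2021).

\bibitem{bergweiler} W. Bergweiler, Iteration of meromorphic functions, \emph{Bull. Amer. Math. Soc.} \textbf{29} (1993), 151--188.

\bibitem{bergpack} W. Bergweiler, On the packing dimension of the Julia set and the escaping set of an entire function, \emph{Israel J. Math.} \textbf{192} (2012), 449--472.

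\bibitem{bergrempe} W. Bergweiler and L. Rempe, The escaping set in transcendental dynamics, arXiv:2507.11370.

\bibitem{brs} W. Bergweiler, P. J. Rippon and G. M. Stallard, Multiply connected wandering domains of entire functions, \emph{Proc. London Math. Soc.} \textbf{107} (2013), 1261--1301.

\bibitem{bishop} C. J. Bishop, A transcendental Julia set of dimension 1, \emph{Invent. Math.} \textbf{212} (2018), 407--460.

\bibitem{burkart} J. Burkart, Transcendental Julia sets with fractional packing dimension, arXiv:1905.07811.

\bibitem{burlaz} J. Burkart and K. Lazebnik, Transcendental Julia sets of minimal Hausdorff dimension, arXiv:2109.05001.

\bibitem{mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{pommerenke} Ch. Pommerenke, \emph{Univalent functions}, Vandenhoeck \& Ruprecht, 1975.

\bibitem{ransford} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

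\bibitem{stallard} G. M. Stallard, The Hausdorff dimension of Julia sets of entire functions II, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{119} (1996), 513--536.

\bibitem{whyburn} G. T. Whyburn, \emph{Topological analysis}, Princeton University Press, 1958.

\bibitem{zhang} X. Zhang, A generalized family of transcendental functions with one dimensional Julia sets, arXiv:1909.02652.

\bibitem{zheng} J.-H. Zheng, On multiply-connected Fatou components in iteration of meromorphic functions, \emph{J. Math. Anal. Appl.} \textbf{313} (2006), 24--37.

\end{thebibliography}

\end{document}
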